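\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\bc}{\mathbf{c}}\newcommand{\be}{\mathbf{e}}\newcommand{\bo}{\mathbf{o}}
\newcommand{\bs}{\mathbf{s}}\newcommand{\bxi}{\bm{\xi}}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bH}{\mathbf{H}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}\newcommand{\bI}{\mathbf{I}}
\newcommand{\KL}{\mathrm{KL}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ot}{\widetilde{O}}

\begin{document}

\begin{center}
{\LARGE\bf Approximating the Volume of a Polytope in Subcubic Time by Multilevel Relaxation of its Constraints}
\end{center}
\begin{center}
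Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The volume of a polytope can be approximated in randomized polynomial time. However, the available algorithms take at least cubic time, even when the number of constraints is proportional to the dimension. We approximate the volume of any polytope with $m$ constraints to relative error $\varepsilon$ in $\Ot(m^{2.574}\varepsilon^{-2})$ arithmetic operations, with polylogarithmic dependence on the aspect ratio. First, we replace the constraints by soft walls and derive a sampler for the resulting distributions that contracts relative entropy at an accelerated rate. Second, we show that walls of width $\lambda$ call for only about $m\lambda$ samples. Narrow walls are therefore rarely sampled, and wide walls are sampled in large batches by rectangular matrix multiplication with one fixed projection matrix. No warm start or prior rounding is assumed.
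\end{abstract}

\section{Introduction}

Volume computation has been a central test problem for Markov chain Monte Carlo since Dyer, Frieze and Kannan \cite{DFK} solved it in randomized polynomial time. For a convex body in $\mathbb{R}^d$ given by a membership oracle, $\Ot(d^3\varepsilon^{-2})$ queries now suffice. This follows from the Gaussian cooling of Cousins and Vempala \cite{CV} and the rounding algorithm of Liu, Peng, Stepin and Tang \cite{LPST}.

For a polytope given by $m$ inequalities, the relevant cost is the number of arithmetic operations. Lee and Vempala \cite{LV} obtained $\Ot(m^2d^{\omega-1/3}\varepsilon^{-2})$, where $\omega$ is the exponent of matrix multiplication. Jia, Laddha, Lee and Vempala \cite{JLLV} obtained $\Ot(md^{3.7})$ for fixed $\varepsilon$. Gu, Shi, Tian and Yang \cite{GSTY} recently reduced the cost of a single uniform sample to $\Ot(m^2d^{\omega-1})$. When $m=O(d)$, all of these bounds exceed $d^3$, whereas linear programming has long been possible in subcubic time \cite{Vaidya,CLS}. In this article, we show that the volume can also be approximated in subcubic time. The cost is
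\[
\Ot(m^{2.574}\varepsilon^{-2}).
\]
This exponent uses the recent bound $\omega\le 9/4$ \cite{OAI}. With the older bounds of Le Gall and Urrutia \cite{LGU} alone, it is $2.586$.

Our method lets each slack variable differ from its true value by a small Gaussian discrepancy. This is the augmentation of Albert and Chib \cite{AC} and of the proximal sampler \cite{LST}. Bradley and Clinch \cite{BC} also use a discrepancy term to reduce simulation to regression with a fixed projection matrix. We reflect each block of variables instead of redrawing it, as in over-relaxation \cite{Adler} and the proximal bouncy particle sampler \cite{CCLZ}. The result is a discrete analogue of billiard dynamics, whose accelerated relaxation was established by Eberle and L\"orler \cite{EL}.

The contributions fall into two groups.
\begin{enumerate}
\item We prove that the discrete sampler contracts relative entropy at the accelerated rate, and we bound its cost away from equilibrium. This gives an approximate centroid in logarithmically many stages. The idea of following the Wasserstein distance along a kinetic flow comes from the continuous-time work of Lu \cite{Lu}; see also \cite{MSWW}. We combine a discrete version with stochastic localization \cite{Eldan,CE}.
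\item We anneal the width of the walls together with a Gaussian factor. The sample size then decreases as sampling becomes more expensive, as in multilevel Monte Carlo \cite{Giles,GLL}. The implementation postpones work on distant constraints, an idea of Mangoubi and Vishnoi \cite{MV}, and batches matrix--vector products, as in \cite{JLLV}.
\end{enumerate}

Section~\ref{sec:prelim} develops the sampler. Section~\ref{sec:method} gives the volume algorithm and the main result, Theorem~\ref{thm:main}. Section~\ref{sec:ill} evaluates the exponent, and Section~\ref{sec:disc} describes the limitations. Appendix A states the known results that we use, and Appendix B contains all proofs.

\section{Preliminary Derivations: A Sampler for Soft Walls}\label{sec:prelim}

Throughout, $c$ and $C$ are positive absolute constants that may change between occurrences, and $\asymp$ denotes equality up to such constants. We write $\varphi$ and $\Phi$ for the standard normal density and distribution function, $\KL$ for relative entropy, and $W$ for the quadratic Wasserstein distance. Applied to random variables, $W$ refers to their laws.

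Let $f$ be one of the two increasing, log-concave \emph{wall functions}
\[
f_0(z)=1\{z>0\},\qquad f_1(z)=\frac{z_+}{1+z_+},
\]
and put $\psi=-\log(f*\varphi)$. Let $\bH$ be an $m\times d$ matrix with orthonormal columns, and let $\bP=\bH\bH^\top$. For $\beta,\rho>0$ and $\bc\in\mathbb{R}^d$, define a density on $\mathbb{R}^d\times\mathbb{R}^m$ by
\begin{equation}\label{joint}
p(\bx,\bz)\propto\exp\Big(-\frac{\rho}{2}|\bx|^2-\bc^\top\bx-\frac12|\bz-\bu|^2\Big)\prod_{i=1}^m f(z_i),\qquad \bu=\beta\mathbf{1}+\bH\bx .
\end{equation}
Our target is the marginal
\[
\pi(\bx)\propto\exp\Big(-\frac{\rho}{2}|\bx|^2-\bc^\top\bx-\sum_i\psi(u_i)\Big),
\]
which is $\rho$-strongly log-concave. Given $\bz$, the vector $\bx$ is $N(\widehat{\bx}(\bz),\sigma^2\bI)$, where
\[
\sigma^2=(1+\rho)^{-1},\qquad \widehat{\bx}(\bz)=\sigma^2\{\bH^\top(\bz-\beta\mathbf{1})-\bc\}.
\]
Given $\bx$, the discrepancies $\xi_i=z_i-u_i$ are independent with densities $q_{u_i}$, where $q_u(\xi)\propto f(u+\xi)\varphi(\xi)$.

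We use two moves.
\begin{enumerate}
\item A \emph{reflection} keeps $\bz$ and replaces $\bx$ by $2\widehat{\bx}(\bz)-\bx$.
\item A \emph{flip} keeps $\bx$ and updates the discrepancies independently. It proposes $\xi\mapsto-\xi$, and rejects with probability
\[
r_u(\xi)=\{1-f(u-\xi)/f(u+\xi)\}_+ .
\]
After a rejection, $\xi$ is redrawn from the density proportional to $r_uq_u$.
\end{enumerate}
Both moves preserve $p$. For the flip, the accepted mass $\min\{q_u(\xi),q_u(-\xi)\}$ is symmetric, and the redraw restores the rejected mass. The flip satisfies the following one-dimensional inequality.

\begin{theorem}\label{thm:flip}
Let $u,u^*\in\mathbb{R}$ and $\xi^*\sim q_{u^*}$. Let $\xi$ have any law $\nu$, and let $\widetilde\xi$ be obtained from $\xi$ by a flip at $u$. Then
\[
W^2(u+\xi,\,u^*+\xi^*)+W^2(u+\widetilde\xi,\,u^*+\xi^*)\le 2(u-u^*)^2+C\,\KL(\nu\|q_u).
\]
\end{theorem}

It is essential that the coefficient of $(u-u^*)^2$ is exactly two. This allows the inequality to be summed along a long trajectory.

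Fix an integer $J$ and put $N=1+\lceil(J/\rho)^{1/2}\rceil$. A \emph{flight} starts from $X_0=\bx$ and draws $X_1\sim p(\bz\mid\bx)$. It then alternates reflections and flips, and we denote the newly produced blocks by $X_2,X_3,\ldots$. Even indices are values of $\bx$, and odd indices are values of $\bz$. The flight stops at an independent time $t\in\{1,\ldots,N-1\}$, chosen with probability proportional to $N-t$. It returns $X_t$ if $t$ is even, and a draw from $p(\bx\mid\bz=X_t)$ if $t$ is odd.

A \emph{sweep} sets $J=\lceil C\log(2+1/\rho)\rceil$, with $C$ large, and repeats the following steps while $\rho<2$.
\begin{enumerate}
\item Run $k$ flights, with $k$ uniform on $\{0,\ldots,J-1\}$. Then run one flight with $t$ conditioned to be odd.
\item Draw $\bo\sim N(\bx,\rho^{-1}\bI)$ and replace $(\rho,\bc)$ by $(2\rho,\bc-\rho\bo)$. The new target is the old one conditioned on $\bo$.
\end{enumerate}
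The sweep ends by drawing $\bz$ given $\bx$ and then $\bx$ given $\bz$. The original parameters are then restored. A sweep has $O(J^2)$ flights and $O(J^2+J^{3/2}\rho^{-1/2})$ moves.

\begin{theorem}\label{thm:sweep}
The kernel $\mathcal{S}$ of a sweep preserves $\pi$, and
\[
\KL(\nu\mathcal{S}\|\pi)\le\tfrac12\KL(\nu\|\pi)
\]
for every law $\nu$. Moreover, $\Var_\pi(\mathcal{S}G)\le\frac12\Var_\pi(G)$ for every $G\in L^2(\pi)$.
\end{theorem}

\section{Methodology}\label{sec:method}

The input is $0<\varepsilon<1/2$ and a polytope
\[
K=\{\bv\in\mathbb{R}^d:\ \bs(\bv)=\bA\bv+\mathbf{b}\ge\mathbf{0}\},
\]
where $\bA$ has $m$ nonzero rows. As usual, $K$ contains the unit ball and lies in the concentric ball of known radius $R$. In particular, $m>d$. Real arithmetic, comparisons, elementary functions, and uniform and normal variates have unit cost.

Put $L=\lceil C_0\log(2mR/\varepsilon)\rceil$, where the constant $C_0$ is chosen last. The notation $\Ot$ hides powers of $L$. An event is \emph{negligible} if its probability is at most $(mL/\varepsilon)^Ce^{-L}$.

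Given an interior point $\bar{\bv}$, put $\bS=\mathrm{diag}\{\bs(\bar{\bv})\}$ and $\mathbf{M}=\bA^\top\bS^{-2}\bA$. We use the coordinates
\[
\bx=\mathbf{M}^{1/2}(\bv-\bar{\bv}),\qquad \bH=\bS^{-1}\bA\mathbf{M}^{-1/2},\qquad \by=\bS^{-1}\bs(\bv)=\mathbf{1}+\bH\bx .
\]
The polytope becomes $\bar K=\{\bx:\by\ge\mathbf{0}\}$, and $\vol(K)=\vol(\bar K)\det(\mathbf{M})^{-1/2}$. We consider the densities
\begin{equation}\label{family}
\pi_{\lambda,\delta}(\bx)\propto\exp\Big\{-\frac{\lambda}{2}|\bx|^2-\sum_i\psi(y_i/\delta)\Big\}.
\end{equation}
Under (\ref{family}), $\bx/\delta$ has the marginal law of (\ref{joint}) with $\beta=1/\delta$, $\rho=\lambda\delta^2$ and $\bc=\mathbf{0}$. The algorithm stores $\by$ and $\bP$, so the matrix square roots are needed only in the analysis.

\subsection{Annealing the Width of the Walls}

Call $\bar{\bv}$ \emph{central} if $C_1^{-1}\le E(y_i)\le C_1$ for every $i$ under the uniform law on $\bar K$. Here $C_1$ is an absolute constant, supplied by Theorem~\ref{thm:center} below. For a central point, take $f=f_1$ and $\delta=\lambda$. Write $\pi_\lambda=e^{-V_\lambda}/Z_\lambda$, where
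\[
V_\lambda(\bx)=\frac{\lambda}{2}|\bx|^2+\sum_i\psi(y_i/\lambda),
\]
and put $n(\lambda)=mL\min(\lambda,1)$.

\begin{theorem}\label{thm:path}
Let $\bar{\bv}$ be central, and let $\lambda\ge e^{-L}$.
\begin{enumerate}
\item[(a)] If $\lambda\le1$, then $|\log\{Z_\lambda/\vol(\bar K)\}|\le Cn(\lambda)$ and $\log E_{\pi_\lambda}(e^{V_\lambda/2})\le Cn(\lambda)$.
\item[(b)] Let $\lambda^+=e^\eta\lambda$ with $0<\eta\le c\{1+n(\lambda)\}^{-1/2}$, and let $G=\exp(V_\lambda-V_{\lambda^+})$. Under $\pi_\lambda$,
\[
E(G)=Z_{\lambda^+}/Z_\lambda,\qquad \Var(G)\le C\eta^2n(\lambda)\,E(G)^2 .
\]
\item[(c)] If $\lambda\ge Cm$, then $Z_\lambda=(2\pi/\lambda)^{d/2}\exp\{-m\psi(0)+O(m/\lambda)\}$.
\end{enumerate}
\end{theorem}

Part (b) shows that doubling $\lambda$ requires only $\Ot(1+n(\lambda)\varepsilon^{-2})$ samples. Part (a) identifies the volume, and it also limits the number of constraints close to a typical point. The slow tail of $f_1$ is chosen for this second purpose.

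\subsection{Computational Considerations}

Between rejections, the sampler acts on each coordinate separately. A rejection adds a multiple of one column of $\bP$. Counting rejections gives the cost of an independent sample.

\begin{theorem}\label{thm:cold}
Let $\bar{\bv}$ be any interior point, let $f\in\{f_0,f_1\}$, and let $\lambda,\delta\ge e^{-L}$. Given $\bP$, one can draw a point within total variation $e^{-L}$ of $\pi_{\lambda,\delta}$ at expected cost
\[
\Ot\{m^2+(m^2+m/\delta)\lambda^{-1/2}\}.
\]
\end{theorem}

In equilibrium, the rejections can be collected into a few products with $\bP$. Products requested by different chains can then be computed together.

\begin{theorem}\label{thm:batch}
Let $\bar{\bv}$ be central, let $\lambda\ge1/m$, and put $T=1+\lambda^{-3/2}$. Consider a sweep for $\pi_\lambda$ that starts from $\pi_\lambda$.
\begin{enumerate}
\item[(a)] It can be computed with $\Ot(T)$ products of $\bP$ with a vector and $\Ot(mT)$ other operations.
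\item[(b)] Let $\lambda\le1$, and let $B\ge1$ be an integer. Outside a negligible event, it can be computed with $\Ot(1+T/B)$ such products and $\Ot[(1+T/B)\{m+(Bm\lambda)^2\}]$ other operations.
\end{enumerate}
\end{theorem}

\subsection{Finding a Central Point}

Let $\omega(a)$ be the exponent of multiplying an $m\times m$ matrix by an $m\times m^a$ matrix. We start from an approximate analytic center, which need not be central. We then repeatedly average it with the mean of a few samples from (\ref{family}), using $f_0$ and $\lambda\asymp1/m$.

\begin{theorem}\label{thm:center}
Outside a negligible event, a central point can be found at expected cost $\Ot(m^{\omega(1/2)+1/2+o(1)})$.
\end{theorem}

\subsection{Implementation of the Volume Algorithm}

\begin{enumerate}
\item Find a central point, and compute $\bP$ and $\det(\mathbf{M})$.
\item Put $\lambda_0=c\varepsilon/(mL)$ and $\lambda_{j+1}=e^{\eta_j}\lambda_j$, where $\eta_j=c\{1+n(\lambda_j)\}^{-1/2}$. Stop at the first index $\ell$ with $\lambda_\ell\ge Cm/\varepsilon$. Put $N_j=\lceil CL\eta_jn(\lambda_j)\varepsilon^{-2}\rceil$.
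\item For each $j<\ell$ with $\lambda_j\ge1/m$, draw one point from $\pi_{\lambda_j}$ by Theorem~\ref{thm:cold}. Make $N_j$ copies, and apply $2L$ independent sweeps to each copy, using Theorem~\ref{thm:batch}.
\item For each $j$ with $\lambda_j<1/m$, put $\lambda_*=c/(mL^3)$ and draw independently from $\pi_{\lambda_j+\lambda_*,\lambda_j}$ with $f=f_1$. Accept each draw with probability $\min\{1,\exp(\lambda_*|\bx|^2/2-1)\}$, until $N_j$ points are accepted.
\item Let $\bar G_j$ be the average of $\exp(V_{\lambda_j}-V_{\lambda_{j+1}})$ over the $N_j$ points. Return
\[
\det(\mathbf{M})^{-1/2}\,(2\pi/\lambda_\ell)^{d/2}\,e^{-m\psi(0)}\prod_{j<\ell}\bar G_j^{-1}.
\]
\end{enumerate}

\begin{theorem}\label{thm:main}
Fix $0<a\le1$ with $\omega(a)\le3a$, and fix
\[
\tau>\max\{\,3(1+a)/2,\ \ \omega(1/2)+1/2\,\}.
\]
The algorithm can be run in $\Ot(m^\tau\varepsilon^{-2})$ operations. With probability at least $3/4$, its output lies between $(1-\varepsilon)\vol(K)$ and $(1+\varepsilon)\vol(K)$.
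\end{theorem}

\section{Illustrations}\label{sec:ill}

We evaluate $\tau$ under several bounds on matrix multiplication. Le Gall and Urrutia \cite{LGU} prove that $\omega(0.31389)=2$ and that
\[
\omega(0.5)\le2.044183,\qquad\omega(0.7)\le2.154399,\qquad\omega(0.75)\le2.187543 .
\]
Convexity of $\omega(\cdot)$ gives $\omega(0.7235)\le2.1700<3(0.7235)$. The bound $\omega(1)\le9/4$ of \cite{OAI} is stated over the complex numbers, and complex arithmetic costs only a constant factor in our model. Interpolating between $0.31389$ and $1$ then gives $\omega(0.7155)\le2.1464<3(0.7155)$. Table~\ref{tab} lists the resulting exponents.

\begin{table}[h]
\centering
\begin{tabular}{lcc}
\toprule
Matrix multiplication bound & $a$ & $\tau$\\
\midrule
Strassen's algorithm, $\omega(a)\le2+0.808a$ & $0.913$ & $2.91$\\
Le Gall and Urrutia & $0.7235$ & $2.586$\\
Le Gall and Urrutia, with $\omega\le9/4$ & $0.7155$ & $2.574$\\
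Conjectural, $\omega=2$ & $2/3$ & any $\tau>5/2$\\
\bottomrule
\end{tabular}
\caption{Admissible exponents in Theorem~\ref{thm:main}.}\label{tab}
\end{table}

\section{Discussion}\label{sec:disc}

The volume of a polytope with $O(d)$ constraints can be approximated in time polynomially smaller than $d^3$. Most samples are drawn with wide walls, where few sequential steps are needed and all chains share one matrix. The proof uses only classical inequalities for log-concave measures, and no bound on the Kannan--Lov\'asz--Simonovits constant.

The result has limitations. We count operations on real numbers and do not analyze bit complexity. The bound is in terms of $m$, so earlier algorithms remain preferable when $m$ is much larger than $d$. We also do not reach the exponent $\omega$, which suffices for the volume of a simplex. The bottleneck occurs near $\lambda=m^{a-1}$, where the two implementations in Theorem~\ref{thm:batch} cost the same.

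\section*{Appendix A: Review of Known Results}

\noindent\textbf{(A1)} Marginals and convolutions of log-concave functions are log-concave \cite{Prekopa}. If $S\ge0$ has a log-concave density and mean $\mu$, then it has an increasing failure rate. Hence \cite{BP}
\[
\Pr(S\le t\mu)\le t,\qquad \Pr(S\ge t\mu)\le e^{1-t},\qquad E(S^2)\le2\mu^2 .
\]
A log-concave vector satisfies $\Pr\{|\bx|\ge t(E|\bx|^2)^{1/2}\}\le Ce^{-ct}$ \cite{Borell}.

\medskip\noindent\textbf{(A2)} Let $\pi\propto e^{-V}$ on a convex set, with $\nabla^2V\succeq\rho\bI$ and $\rho>0$. The Brascamp--Lieb inequality \cite{BL} and Talagrand's inequality \cite{OV} state that
\[
\Var_\pi(F)\le E_\pi\{\nabla F^\top(\nabla^2V)^{-1}\nabla F\},\qquad W^2(\nu,\pi)\le2\,\KL(\nu\|\pi)/\rho .
\]
Centered linear functionals of unit norm are sub-Gaussian with variance proxy $1/\rho$.

\medskip\noindent\textbf{(A3)} For any laws $\nu$ and $\pi$, $E_\nu(Y)\le\KL(\nu\|\pi)+\log E_\pi(e^Y)$. We also use the chain rule, convexity and data processing for relative entropy.

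\medskip\noindent\textbf{(A4)} The function $\omega(a)$ is convex \cite{LR}. Splitting into blocks gives $\omega(a')\le\omega(a)+a'-a$ for $a'\ge a$. Inverses and determinants of $m\times m$ matrices cost $m^{\omega(1)+o(1)}$ operations \cite{BH}.

\medskip\noindent\textbf{(A5)} In $\Ot(m^{\omega(1/2)+1/2+o(1)})$ operations, one can find an interior point $\bv^\circ$ such that
\[
\sum_i s_i(\bv)/s_i(\bv^\circ)\le2m\qquad\text{for all }\bv\in K .
\]
This is standard path following with lazy updates \cite{NN,Karmarkar,Vaidya}, and we recall the count. At the exact analytic center the sum equals $m$. Starting from the origin, $\Ot(\sqrt m)$ short Newton steps give slacks within a factor of two of those at the center. Each step changes $(\log s_i)_i$ by $O(1)$ in Euclidean norm, and it may use a Hessian formed from slacks with a small constant relative error. Hence $\Ot(m)$ stored slacks change in total. The Woodbury identity applies these changes in $\Ot(\sqrt m)$ groups of size at most $\sqrt m$, each at cost $m^{\omega(1/2)+o(1)}$.

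\section*{Appendix B: Proofs}

\noindent\textbf{One-dimensional estimates.}
Put $g=-\psi'$. Differentiation gives $g(u)=E_{q_u}(\xi)$ and $\psi''(u)=1-\Var_{q_u}(\xi)$. Up to constant factors, these functions are as follows:
\begin{equation}\label{orders}
\begin{array}{l|ccc}
 & \psi(u) & g(u) & \psi''(u)\\ \hline
u\le0 & (1-u)^2 & 1-u & 1\\
u\ge0,\ f=f_0\quad & \ \varphi(u)/(1+u)\ & \varphi(u) & (1+u)\varphi(u)\\
u\ge0,\ f=f_1 & (1+u)^{-1} & \ (1+u)^{-2}\ & (1+u)^{-3}
\end{array}
\end{equation}
All three are continuous and positive. Positivity of $\psi''$ is classical for the truncated normal, and follows from (A2) for $f_1$. It therefore suffices to check the two tails.

Integration by parts gives $E\{z(z-u)\}\le2$ for $z=u+\xi$. Thus $E(z)\le2/|u|$ for $u<0$. With (A1), this gives the first row and $\psi'''(u)=O(|u|^{-3})$ as $u\to-\infty$. The second row follows from $f_0*\varphi=\Phi$. For the third, write $1-f_1$ as a bounded, compactly supported function plus a smooth function that equals $(1+z)^{-1}$ for large $z$ and is constant for very negative $z$. It follows that the $j$th derivative of $1-f_1*\varphi$ is asymptotic to $(-1)^jj!\,u^{-1-j}$ as $u\to\infty$. This proves (\ref{orders}), and also
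\begin{equation}\label{third}
|u\psi'''(u)|\le C\psi''(u)\qquad\text{for }f=f_1 .
\end{equation}

Rejection occurs only when $\xi>0$. The redrawn value is positive, with mean
\[
\bar\xi_u=E_{q_u}(\xi r_u)/E_{q_u}(r_u)=g(u)/E_{q_u}(r_u).
\]
Define the \emph{impulse}
\[
I(\xi)=E(\xi+\widetilde\xi\mid\xi)=r_u(\xi)(\xi+\bar\xi_u)\ge0,\qquad\text{so that}\quad E_{q_u}(I)=2g(u).
\]
If $u\le0$, then $r_u=1$ and $I=\xi+g(u)$. If $u\ge0$, then $q_u\le C\varphi$, and for $\xi>0$,
\begin{equation}\label{rej}
r_u(\xi)=1\{\xi\ge u\}\quad(f=f_0),\qquad r_u(\xi)\le\frac{C(1+\xi)}{(1+u)^2}+1\{\xi>u/2\}\quad(f=f_1).
\end{equation}
The second bound uses $(\log f_1)'(z)\le z^{-2}$. For $f_0$ we have $c\le\bar\xi_u\le1+u$. For $f_1$, (\ref{orders}) and (\ref{rej}) give $\bar\xi_u\ge c$, and Cauchy--Schwarz gives $\bar\xi_u\le E_{q_u}(\xi^2r_u)/g(u)\le C$. Consequently, for both wall functions, $\bar\xi_u\ge c$ for every $u$, and for $u\ge0$,
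\begin{equation}\label{imp}
I\le C(1+\xi_+)r_u,\qquad uI\le C(1+\xi^2),\qquad E_{q_u}(I^2)\le C\psi''(u).
\end{equation}

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:flip}.}
Put $D=\KL(\nu\|q_u)$, $w=u-u^*$, $g=g(u)$, $g^*=g(u^*)$ and $W_0=W(q_u,q_{u^*})$. Also put $Q=w(g^*-g)\ge0$.

By monotone likelihood ratios, the law of $\xi$ under $q_u$ decreases stochastically in $u$, and the law of $u+\xi$ increases. Under the quantile coupling, the difference of the two discrepancies therefore has constant sign and magnitude at most $|w|$. The same holds for the two values of $z$. Hence
\begin{equation}\label{mono}
W_0^2\le Q,\qquad\text{and the two conditional laws of $z$ are within distance $|w|$.}
\end{equation}

By (A2) and data processing, both $W^2(\xi,\xi^*)$ and $W^2(\widetilde\xi,\xi^*)$ are at most $\{W_0+(2D)^{1/2}\}^2\le\frac32W_0^2+6D$. Translation gives
\[
W^2(u+\xi,u^*+\xi^*)=w^2+2w\{E(\xi)-g^*\}+W^2(\xi,\xi^*),
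\]
and likewise for $\widetilde\xi$. With $\iota=E_\nu(I)/2\ge0$, it therefore suffices to prove that
\[
\Omega:=4w(\iota-g^*)+3W_0^2\le CD .
\]
By (\ref{mono}),
\begin{equation}\label{omega}
\Omega\le4w(\iota-g)-Q .
\end{equation}

\emph{Case $w<0$.} We first note that
\begin{equation}\label{lower}
(g-\iota)_+^2\le C\psi''(u)D .
\end{equation}
For $u\ge0$ this follows from (A3), (\ref{imp}) and the bound $\log E e^{-t(I-EI)}\le t^2E(I^2)/2$, valid for $t\ge0$ and $I\ge0$. For $u\le0$ it follows from (A2) and (\ref{orders}).

If $g^*\ge g/2$, then (\ref{orders}) gives $\psi''\ge c\psi''(u)$ on $[u,u^*]$. Thus $Q\ge c\psi''(u)w^2$, and (\ref{omega}) and (\ref{lower}) give $\Omega\le CD$. If $g^*<g/2$ and $g-\iota\le g/8$, then (\ref{omega}) gives $\Omega\le0$. Finally, if $g-\iota>g/8$, then (\ref{lower}) and (\ref{orders}) give
\[
D\ge cg^2/\psi''(u)\ge c\psi(u).
\]
Convexity gives $|w|g^*\le\psi(u)$. Since $f\le1$, both $q_u$ and $q_{u^*}$ have entropy at most $\psi(u)$ relative to $\varphi$. Hence $W_0^2\le8\psi(u)$ by (A2), and $\Omega\le4|w|g^*+3W_0^2\le CD$.

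\emph{Case $w>0$.} Let $t=w/\kappa$, where $\kappa$ is a large constant, and let $\Lambda(t)=\log E_{q_u}e^{t(I-2g)}$. By (A3),
\[
4w(\iota-g)\le2\kappa\{D+\Lambda(t)\}.
\]
We show that $\Lambda(t)\le CQ/\kappa^2$, with $C$ independent of $\kappa$. Then (\ref{omega}) gives $\Omega\le2\kappa D$ once $\kappa\ge2C$.

Suppose that $u\le2$ or $w\ge2u$. Then $Q\ge cw^2$ by (\ref{orders}). Also $\Lambda(t)\le Ct^2$, because $I-2g$ has bounded sub-Gaussian norm by (A2) for $u\le0$ and by (\ref{imp}) for $u\ge0$.

Now suppose that $u>2$ and $w<2u$. Then $Q\ge cw^2\psi''(u-w/4)$ by (\ref{orders}), while $\Lambda(t)\le t^2E(I^2e^{tI})/2$ and $t\le2u/\kappa$. For $f_0$ we have $I\le3\xi1\{\xi\ge u\}$, so
\[
E(I^2e^{tI})\le Cu\varphi(u)e^{3tu}\le Cu\varphi(u)e^{uw/8}\le C\psi''(u-w/4).
\]
For $f_1$, on $0<\xi\le u/2$ we have $I\le C(1+\xi)^2/u^2$ and $tI\le C(1+\xi)$. On $\xi>u/2$ we have $I\le C\xi$ and $tI\le\xi^2/4$. Thus $E(I^2e^{tI})\le Cu^{-4}\le C\psi''(u-w/4)$. \hfill$\square$

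\bigskip\noindent\textbf{Proof of Theorem \ref{thm:sweep}.}
Every step preserves its current target, so the sweep preserves $\pi$. We may assume that $h=\KL(\nu\|\pi)$ is finite.

\emph{One flight.} Let $a_t$ and $h_t$ be the squared Wasserstein distance and the relative entropy of $X_t$ with respect to the corresponding marginal of $p$. The pair $(X_{t-1},X_t)$ has relative entropy at most $h_0$. The expected conditional relative entropy of $X_{t-1}$ given $X_t$ is therefore at most $h_0-h_t$. Also $a_1\le a_0$, by (\ref{mono}).

Let $t$ be odd. Then $X_{t\pm1}=\widehat{\bx}(X_t)\pm\bm\zeta$ for a random vector $\bm\zeta$. Couple $X_t$ optimally with a stationary $\bz^*$. Given these two, couple $\bm\zeta$ optimally with $\bm\zeta^*\sim N(\mathbf{0},\sigma^2\bI)$. Both vectors $\widehat{\bx}(\bz^*)\pm\bm\zeta^*$ have law $\pi$. The parallelogram identity and (A2) give
\begin{equation}\label{odd}
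a_{t-1}+a_{t+1}\le2\sigma^4a_t+4(h_0-h_t).
\end{equation}

Let $t\ge2$ be even, and couple $\bx=X_t$ optimally with $\bx^*\sim\pi$. Expose the coordinates of $X_{t-1}$ and $X_{t+1}$ in order. At coordinate $i$, apply Theorem~\ref{thm:flip} to the conditional law of $\xi_i$ given $\bx$ and $\xi_1,\ldots,\xi_{i-1}$. This couples each of $X_{t\pm1}$ with a vector of conditional law $p(\bz\mid\bx^*)$. Since $|\bu-\bu^*|=|\bx-\bx^*|$, the chain rule gives
\begin{equation}\label{even}
a_{t-1}+a_{t+1}\le2a_t+C(h_0-h_t).
\end{equation}

Sum (\ref{odd}) and (\ref{even}) with weights $N-t$, and use
\[
\sum_{t=1}^{N-1}(N-t)(a_{t+1}-2a_t+a_{t-1})=a_N-a_0-N(a_1-a_0)\ge-a_0 .
\]
Odd indices carry at least half of the total weight $\binom N2\ge J/(2\rho)$. Moreover $a_0\le2h_0/\rho$, and $1-\sigma^4\ge\rho/3$ for $\rho<2$. For the random stopping index $t$, we obtain
\begin{equation}\label{flight}
\rho\,E(a_t\mid t\text{ odd})\le Ch_0/J+C\{h_0-E(h_t)\}.
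\end{equation}

\emph{One value of $\rho$.} The output of a flight has relative entropy at most $E(h_t)$. Hence the terms $h_0-E(h_t)$ sum to at most $h$ over successive flights. Drawing $\bx$ given $\bz$ does not increase $W$, and $W^2$ is convex under mixtures. Averaging (\ref{flight}) over $k$ shows that the law $\nu'$ after step 1 of the sweep satisfies
\[
\KL(\nu'\|\pi)\le h,\qquad\rho\,W^2(\nu',\pi)\le Ch/J .
\]

\emph{The whole sweep.} By convexity, the law of $\bo$ has entropy at most $\rho W^2(\nu',\pi)/2\le Ch/J$ relative to its stationary law. The expected conditional relative entropy of $\bx$ given $\bo$ is at most $h$. Let $\theta(\rho)$ be the entropy contraction factor of the part of the sweep that starts at $\rho$, maximized over $\bc$. The chain rule gives
\[
\theta(\rho)\le C/J+\theta(2\rho)\qquad(\rho<2).
\]
For $\rho\ge2$, the last two draws give relative entropy at most $\sigma^2a_1/2\le\sigma^2h_0/\rho\le h_0/6$. Our choice of $J$ therefore makes the overall factor at most $1/2$.

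Finally, apply this bound to $(1+tF)\pi$, with $F$ bounded and centered, and let $t\to0$. This shows that the adjoint of $\mathcal{S}$ has squared norm at most $1/2$ on centered functions. The same then holds for $\mathcal{S}$. \hfill$\square$

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:path}.}
(a) Under the uniform law on $\bar K$, (A1) and centrality give $E|\bx|^2\le Cm$ and $\Pr(y_i\le t)\le C_1t$. By (\ref{orders}), $E\psi(y_i/\lambda)\le C\lambda\log(2/\lambda)$. Jensen's inequality yields
\begin{equation}\label{zlow}
\int e^{-2V_\lambda}\ge\vol(\bar K)\,e^{-Cn(\lambda)}.
\end{equation}

The function $\Gamma(\mathbf{t})=\vol\{\bx:\by+\mathbf{t}\ge\mathbf{0}\}$ is log-concave by (A1). Tightening only the $i$th constraint by $t$ retains a fraction at least $1-C_1t$ of the volume. Every coordinate of a supergradient of $\log\Gamma$ at zero is therefore at most $C_1$. Hence
\[
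\Gamma(\mathbf{t})\le\vol(\bar K)\exp\Big(C_1\sum_it_i\Big)\qquad\text{for }\mathbf{t}\ge\mathbf{0}.
\]
Let $\zeta_1,\ldots,\zeta_m$ be independent with distribution function $e^{-\psi/4}$. Their negative parts are sub-Gaussian by (\ref{orders}). Dropping the quadratic term of $V_\lambda$ gives
\begin{equation}\label{zup}
\int e^{-V_\lambda/4}\le E\,\Gamma(-\lambda\bm\zeta)\le\vol(\bar K)\{Ee^{C_1\lambda(\zeta_1)_-}\}^m\le\vol(\bar K)\,e^{Cm\lambda}.
\end{equation}
Since $V_\lambda\ge0$, (\ref{zlow}) and (\ref{zup}) imply both claims.

(b) Write $V_\lambda=\sum_iv_\lambda(y_i)$, where $v_\lambda(y)=\lambda(y-1)^2/2+\psi(y/\lambda)$. Let primes denote derivatives in $y$, and let a dot denote the derivative in $\log\lambda$. Then $\dot v=\lambda(y-1)^2/2+u\,g(u)$ with $u=y/\lambda$. By (\ref{orders}) and (\ref{third}),
\[
|\dot v|\le Cv,\qquad|\dot v''|\le Cv'',\qquad(\dot v')^2\le Cvv''.
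\]
Thus $v$ and $v''$ change by factors $e^{O(\eta)}$ between $\lambda$ and $\lambda^+$. The difference $\Delta=v_{\lambda^+}-v_\lambda$ satisfies
\[
|\Delta|\le C\eta v_\lambda,\qquad|\Delta''|\le C\eta v_\lambda'',\qquad(\Delta')^2\le C\eta^2v_\lambda v_\lambda''.
\]

For $0\le\theta\le2$, put $U_\theta=V_\lambda+\theta\sum_i\Delta(y_i)$ and $Z(\theta)=\int e^{-U_\theta}$. Write $E_\theta$ for expectation under $e^{-U_\theta}/Z(\theta)$. As $\eta$ is small, $V_\lambda/2\le U_\theta\le2V_\lambda$ and $v_\lambda''+\theta\Delta''\ge v_\lambda''/2$. For a positive diagonal matrix $\mathbf{D}$ we have $\bH(\bH^\top\mathbf{D}\bH)^{-1}\bH^\top\preceq\mathbf{D}^{-1}$. Therefore (A2) gives
\[
\frac{d^2}{d\theta^2}\log Z(\theta)=\Var_\theta\Big\{\sum_i\Delta(y_i)\Big\}\le2E_\theta\sum_i\frac{\Delta'(y_i)^2}{v_\lambda''(y_i)}\le C\eta^2E_\theta(U_\theta).
\]
If $\lambda\le1$, then $E_\theta(U_\theta)\le2\log E_\theta(e^{U_\theta/2})\le Cn(\lambda)$ by (\ref{zlow}) and (\ref{zup}). If $\lambda>1$, convexity and integration by parts give $E_\theta(U_\theta)\le U_\theta(\mathbf{0})+d\le Cm$. Hence
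\[
E(G^2)/E(G)^2=Z(2)Z(0)/Z(1)^2\le\exp\{C\eta^2n(\lambda)\}.
\]
The exponent is bounded, which proves (b).

(c) For $\lambda\ge1$ we have $|\sum_i\psi(y_i/\lambda)-m\psi(0)|\le C(m+|\bx|^2)/\lambda$. Integrate the resulting upper and lower bounds against $e^{-\lambda|\bx|^2/2}$. \hfill$\square$

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:cold}.}
We use the units of (\ref{joint}), with initial parameters $\rho_0=\lambda\delta^2$ and $\bc=\mathbf{0}$.

\emph{Accuracy.} Write $\pi=e^{-V}/Z$, and start from $N(\mathbf{0},\sigma_0^2\bI)$ with $\sigma_0^2=(1+\rho_0)^{-1}$. Under this law $E(V)\le Cm$, and $Z\le(2\pi/\rho_0)^{d/2}$. The initial relative entropy is therefore at most
\[
Cm+(d/2)\log(1+1/\rho_0)=\Ot(m).
\]
By Theorem~\ref{thm:sweep} and Pinsker's inequality, $O(L)$ sweeps suffice. Nonnegativity of the initial relative entropy also gives $Z\ge e^{-Cm}\sigma_0^d$, so
\begin{equation}\label{expmom}
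\log E_\pi\exp(\rho_0|\bx|^2/4)=\Ot(m).
\end{equation}

\emph{Cost of the moves.} Store $\bu$, $\bxi$, $\bw=\bP\bxi$ and $\bH\bc$. A reflection is the update
\begin{equation}\label{refl}
\bm\Delta=2\sigma^2\{\bw-\bH\bc-\rho(\bu-\beta\mathbf{1})\},\qquad(\bu,\bxi,\bw)\leftarrow(\bu+\bm\Delta,\ \bxi-\bm\Delta,\ \bw-\bm\Delta).
\end{equation}
A flip is the update
\begin{equation}\label{flip}
(\bxi,\bw)\leftarrow(-\bxi+\be,\ -\bw+\bP\be),
\end{equation}
where $\be\ge\mathbf{0}$ is supported on the rejected coordinates. Each move and each rejection thus costs $O(m)$. The other steps of a sweep need $\Ot(1)$ products with $\bP$.

Each scalar draw takes $O(1)$ expected trials of rejection sampling. For $q_u$, propose $\xi$ from $\varphi$ if $u\ge0$. If $u<0$, propose $z$ from a gamma law with rate $1-u$ and shape one for $f_0$ or two for $f_1$. For the redraw, propose from $q_u$ if $u\le2$. If $u>2$, propose $u$ plus an exponential of rate $u$ for $f_0$, and use the envelope $Cu^{-2}(1+\xi^2)\varphi(\xi)$ for $f_1$.

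\emph{Number of rejections.} Condition on the numbers and lengths of the flights. Consider one flight with current parameters $(\rho,\bc)$, where $\rho_0\le\rho<2$. Let $\bx_0,\bx_1,\ldots$ be its successive values of $\bx$, and let $\be_j$ belong to the flip at $\bx_j$. Then
\[
\bx_{j+1}-2\bx_j+\bx_{j-1}=2\sigma^2\{\bH^\top\be_j-2(\rho\bx_j+\bc)\}.
\]
Take the inner product with $\bx_j$, use $\bH\bx_j=\bu_j-\beta\mathbf{1}$, and sum by parts over the $k$ flips. Since $\sigma^2\ge1/3$, we obtain
\begin{align}
\beta\sum_{j=1}^k\mathbf{1}^\top\be_j\le{}&\sum_{j=1}^k\bu_j^\top\be_j+C\sum_{j=1}^k\big\{|\bx_{j+1}-\bx_j|^2+|\bx_j|\,|\rho\bx_j+\bc|\big\}\nonumber\\
&+C|\bx_1|\,|\bx_1-\bx_0|+C|\bx_k|\,|\bx_{k+1}-\bx_k| .\label{virial}
\end{align}

Consider a run started from $\pi$. There $\bx_{j+1}-\bx_j\sim N(\mathbf{0},4\sigma^2\bI)$. If $\bo_l$ is the observation made at precision $\rho_l$ in the current sweep, then
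\[
\rho\bx+\bc=\rho_0\bx+\sum_l\rho_l(\bx-\bo_l),
\]
and the last sum is $N(\mathbf{0},(\rho-\rho_0)\bI)$. Also $q_u\le C\varphi$ for $u>0$. The actual run has entropy $\Ot(m)$ relative to this stationary run. By (A3) and (\ref{expmom}), each of
\[
|\bx_{j+1}-\bx_j|^2,\qquad\rho_0|\bx_j|^2,\qquad|\rho\bx_j+\bc|^2/\rho,\qquad\sum_{i:u_i>0}\xi_i^2
\]
therefore has expectation $\Ot(m)$ in the actual run. In particular, $E(\bu_j^\top\be_j)\le\Ot(m)$ by (\ref{imp}).

As $k=\Ot(\rho^{-1/2})$, the right side of (\ref{virial}) has expectation $\Ot(m\rho_0^{-1/2})$. Each rejection contributes at least $\bar\xi_u\ge c$ to $\mathbf{1}^\top\be_j$ in conditional expectation. The expected number of rejections in all $\Ot(1)$ flights is thus
\[
\Ot(m\rho_0^{-1/2}/\beta)=\Ot(m\lambda^{-1/2}).
\]
There are $\Ot(1+\delta^{-1}\lambda^{-1/2})$ moves, and the stated cost follows. \hfill$\square$

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:batch}.}
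Here $\rho_0=\lambda^3$, so (a) follows from (\ref{refl}) and (\ref{flip}). Scalar draws can be cut off after $O(L)$ trials, with negligible probability of failure.

For (b), note that the pair $(\bx,\bz)$ has its stationary law at every step. By Theorem~\ref{thm:path}(a), (\ref{orders}) and Gaussian tail bounds, the following hold throughout the sweep outside a negligible event:
\begin{equation}\label{load}
\sum_i\frac{1}{1+(u_i)_+}\le\Ot(m\lambda),\qquad|\Delta_i|\le L,\qquad|\xi_i|\le L\ \text{ whenever }u_i>0 .
\end{equation}
By (\ref{rej}), each rejection probability is then at most $CL/\{1+(u_i)_+\}$. A Chernoff bound shows that each flip has $\Ot(m\lambda)$ rejections, outside a further negligible event.

Divide each flight into blocks of at most $B$ reflections and $B$ flips. There are $\Ot(1+T/B)$ blocks. Implement each rejection by comparing an independent uniform variate with $r_u$. At the start of a block, \emph{mark} coordinate $i$ if $u_i<2BL$, or if one of its $B$ uniforms is below $2CL/u_i$. The marks can be drawn in $O(m)$ operations. The uniforms of a marked coordinate can then be drawn from their conditional law in $O(B)$ operations.

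Coordinate $i$ is marked with probability at most $CBL/\{1+(u_i)_+\}$. Hence there are $\Ot(Bm\lambda)$ marks, outside a negligible event. By (\ref{load}), an unmarked $u_i$ stays above half of its initial value, so that coordinate has no rejection in the block.

We simulate only the marked coordinates, using the corresponding entries of $\bP$. This costs $\Ot\{(Bm\lambda)^2\}$ and determines every $\be_j$ in the block. For an unmarked $i$, (\ref{refl}) and (\ref{flip}) form an affine recursion for $(u_i,\xi_i,w_i)$ with input $(\bP\be_j)_i$. Its final value is the value under zero input plus $\sum_j\bm\gamma_j(\bP\be_j)_i$, where the $\bm\gamma_j\in\mathbb{R}^3$ do not depend on $i$. The coefficients of the recursion take $O(B)$ operations to compute. Three products with $\bP$ and $O(m)$ further operations then update all unmarked coordinates. \hfill$\square$

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:center}.}
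Take $f=f_0$, $\delta=1/(mL)$ and $\lambda=c_*/m$, where $c_*$ is a small constant. For the current point $\bar{\bv}$, let $\nu$ have density $1_{\bar K}\,e^{-\lambda|\bx|^2/2}/Z_\nu$.

\emph{Estimating the mean slacks of $\nu$.} If $\mathbf{g}$ is standard normal in $\mathbb{R}^m$, then $\prod_i\Phi(y_i/\delta)=\Pr(\by\ge\delta\mathbf{g})$. This event implies $\bx\in(1+\delta\|\mathbf{g}\|_\infty)\bar K$. By scaling, the normalizing constant of $\pi_{\lambda,\delta}$ is at most
\[
Z_\nu\,E(1+\delta\|\mathbf{g}\|_\infty)^d\le CZ_\nu .
\]
On $(1-1/m)\bar K$ we have $\prod_i\Phi(y_i/\delta)\ge\Phi(L)^m\ge1/2$. This set has $\nu$-measure at least $(1-1/m)^d\ge1/e$. Hence $\pi_{\lambda,\delta}(\bar K)\ge c$, and $\pi_{\lambda,\delta}$ conditioned on $\bar K$ has density at most $C\nu$.

Use Theorem~\ref{thm:cold} to draw $CL$ independent points from this conditional law, and let $\widehat{\bv}$ be their average in the original coordinates. By (A1) and Chernoff bounds, outside a negligible event,
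\begin{equation}\label{avg}
s_i(\widehat{\bv})\asymp E_\nu(s_i)\qquad\text{for all }i,
\end{equation}
with constants independent of $c_*$. The expected cost, including the computation of $\bP$, is $\Ot(m^{5/2}+m^{\omega(1)+o(1)})$.

\emph{Progress.} Start with $\bar{\bv}=\bv^\circ$ from (A5), and repeatedly replace $\bar{\bv}$ by $(\bv^\circ+\widehat{\bv})/2$. In the current coordinates, let $\mu_i=E(y_i)$ and $\Xi=E|\bx|^2$ under the uniform law, and put $\Theta=\max_i\mu_i$. Since $\bs(\bar{\bv})\ge\bs(\bv^\circ)/2$, we always have $\sum_i\mu_i\le4m$. By (A1),
\[
\Xi\le m+2\sum_i\mu_i^2\le m+8m\Theta .
\]
The event $\{y_i\ge\mu_i/2,\ |\bx|^2\le4\Xi\}$ has uniform probability at least $1/4$. Applying (A1) to $\nu$ gives
\[
\tfrac14e^{-2\lambda\Xi}\le\nu(y_i\ge\mu_i/2)\le\exp\Big\{1-\frac{\mu_i}{2E_\nu(y_i)}\Big\}.
\]
Thus $\mu_i/E_\nu(y_i)\le5+4\lambda\Xi$. By (\ref{avg}), the next value of $\Theta$ is at most $C(1+c_*\Theta)$. For small $c_*$, this is at most $C+\Theta/2$.

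Initially $\Theta\le2m$, so $\Theta\le C$ after $O(\log m)$ stages. At that stage $\lambda\Xi\le C$, and Jensen's inequality shows that $\nu$ is at most a constant multiple of the uniform law. The argument for (\ref{avg}) now applies with the uniform law in place of $\nu$, so the last $\widehat{\bv}$ is central. The cost bound follows from (A4) and (A5), since $\omega(1/2)\ge2$. \hfill$\square$

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:main}.}
\emph{Accuracy.} For $\lambda\le1$, Theorem~\ref{thm:path}(a) gives $E_{\pi_\lambda}|\bx|^2\le CmL$. By (A1), the event $\lambda_*|\bx|^2>2$ is negligible under $\pi_\lambda$. With exact proposals, a point accepted in step 4 has density proportional to
\[
\pi_{\lambda_j}(\bx)\min\{1,\exp(1-\lambda_*|\bx|^2/2)\},
\]
which is negligibly far from $\pi_{\lambda_j}$ in total variation. By coupling, we may therefore suppose that the starting points in step 3 and the accepted points in step 4 are independent and have exactly the laws $\pi_{\lambda_j}$.

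The averages $\bar G_j$ are then independent, with means $Z_{\lambda_{j+1}}/Z_{\lambda_j}$. In step 3, the values of $G$ from two copies have covariance
\[
\Var(\mathcal{S}^{2L}G)\le4^{-L}\Var(G)\le\Var(G)/N_j,
\]
by Theorem~\ref{thm:sweep}. By Theorem~\ref{thm:path}(b), the relative variance of $\bar G_j$ is at most $C\eta_j^2n(\lambda_j)/N_j$. Since $\sum_j\eta_j=O(L)$, a large constant in the definition of $N_j$ makes the relative variance of $\prod_j\bar G_j$ at most $\varepsilon^2/1000$. By Chebyshev's inequality, this product is within a factor $1\pm\varepsilon/4$ of $Z_{\lambda_\ell}/Z_{\lambda_0}$ with probability at least $0.98$.

Parts (a) and (c) of Theorem~\ref{thm:path} bound the relative errors at the two ends of the schedule by $\varepsilon/10$ each. Finally, $\psi(u)$ can be evaluated to additive error $e^{-L}$ in $\Ot(1)$ operations by piecewise Taylor expansion of its integrand. For $u<0$, one first factors out $\varphi(u)$ and rescales $z$ by $1-u$. These evaluations change the output by a relative amount less than $\varepsilon/10$. The total relative error is at most $\varepsilon$.

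\emph{Cost.} Step 1 is covered by Theorem~\ref{thm:center} and (A4). Divide the schedule into $O(L)$ ranges, in each of which $\lambda_j\asymp\lambda$, with $1/m$ and $1$ among the endpoints. A range contains $O(\{1+n(\lambda)\}^{1/2})$ indices and requires $\Ot(1+n(\lambda)\varepsilon^{-2})$ points.

Suppose that $\lambda<1/m$. Step 4 accepts with probability at least $1/e$, and each draw costs $\Ot(m^{3/2}/\lambda)$ by Theorem~\ref{thm:cold}. Since $\lambda\ge c\varepsilon/(mL)$, the range costs $\Ot(m^{5/2}\varepsilon^{-2})$.

Suppose that $\lambda\ge1/m$. The starting points in the range cost $\Ot(m^{5/2})$ in total, by Theorem~\ref{thm:cold}. Write $m\min(\lambda,1)=m^b$, with $0\le b\le1$, so that $T\asymp m^{3(1-b)/2}$. Divide the copies into $\Ot(\varepsilon^{-2})$ groups of at most $\lceil m^b\rceil$ chains. All chains use the same matrix $\bP$. One matrix multiplication, at cost $m^{\omega(b)+o(1)}$, supplies the next requested product to every chain in a group.

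If $b\ge a$, use Theorem~\ref{thm:batch}(a). By (A4), the cost of a group has exponent
\[
\tfrac32(1-b)+\omega(b)\le\tfrac32(1-b)+3a+(b-a)\le\tfrac32(1+a).
\]
If $b<a$, use Theorem~\ref{thm:batch}(b) with $B=\lceil m^{3(a-b)/2}\rceil$. Then $1+T/B=O(m^{3(1-a)/2})$. Each block costs the group
\[
\Ot\big(m^{\omega(b)+o(1)}+m^{1+b}+B^2m^{3b}\big)=\Ot(m^{3a+o(1)}),
\]
so the exponent is again $3(1+a)/2$.

Outside the negligible events, the expected total cost is therefore $\Ot(m^\tau\varepsilon^{-2})$. Stopping the algorithm at ten times this bound adds at most $0.1$ to the probability of failure. The probability of success remains above $3/4$. \hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{Adler} S. L. Adler. Over-relaxation method for the Monte Carlo evaluation of the partition function for multiquadratic actions. \emph{Phys. Rev. D} 23, 1981.
\bibitem{AC} J. H. Albert and S. Chib. Bayesian analysis of binary and polychotomous response data. \emph{J. Amer. Statist. Assoc.} 88, 1993.
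\bibitem{BP} R. E. Barlow and F. Proschan. \emph{Statistical Theory of Reliability and Life Testing}. Holt, Rinehart and Winston, 1975.
\bibitem{Borell} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12, 1974.
\bibitem{BC} J. R. Bradley and M. Clinch. Generating independent replicates directly from the posterior distribution for a class of spatial latent Gaussian process models. arXiv:2203.10028.
\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{BH} J. R. Bunch and J. E. Hopcroft. Triangular factorization and inversion by fast matrix multiplication. \emph{Math. Comp.} 28, 1974.
\bibitem{CCLZ} F. Chen, S. Chewi, J. Lu and M. S. Zhang. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905.
\bibitem{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS}, 2022.
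\bibitem{CLS} M. B. Cohen, Y. T. Lee and Z. Song. Solving linear programs in the current matrix multiplication time. \emph{STOC}, 2019.
\bibitem{CV} B. Cousins and S. Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM J. Comput.} 47, 2018.
\bibitem{DFK} M. Dyer, A. Frieze and R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{J. ACM} 38, 1991.
\bibitem{EL} A. Eberle and F. L\"orler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. arXiv:2412.16710.
\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem{GLL} R. Ge, H. Lee and J. Lu. Estimating normalizing constants for log-concave distributions: algorithms and lower bounds. \emph{STOC}, 2020.
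\bibitem{Giles} M. B. Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.} 56, 2008.
\bibitem{GSTY} A. Gu, B. Shi, K. Tian and H. Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
\bibitem{JLLV} H. Jia, A. Laddha, Y. T. Lee and S. Vempala. Reducing isotropy and volume to KLS: faster rounding and volume algorithms. arXiv:2008.02146.
\bibitem{Karmarkar} N. Karmarkar. A new polynomial-time algorithm for linear programming. \emph{Combinatorica} 4, 1984.
\bibitem{LGU} F. Le Gall and F. Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith--Winograd tensor. \emph{SODA}, 2018.
\bibitem{LST} Y. T. Lee, R. Shen and K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. \emph{COLT}, 2021.
\bibitem{LV} Y. T. Lee and S. Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. \emph{STOC}, 2018.
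\bibitem{LPST} Y. P. Liu, R. Peng, A. Stepin and C. Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
\bibitem{LR} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.} 23, 1983.
\bibitem{Lu} J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. Preprint, 2026.
\bibitem{MV} O. Mangoubi and N. K. Vishnoi. Faster polytope rounding, sampling, and volume computation via a sublinear ball walk. \emph{FOCS}, 2019.
\bibitem{MSWW} S. Mitra, V. Srinivasan, X. Wang and A. Wibisono. Accelerated mixing time of randomized Hamiltonian Monte Carlo. arXiv:2607.12902.
\bibitem{NN} Y. Nesterov and A. Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem{OAI} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
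\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.
\bibitem{Prekopa} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
\bibitem{Vaidya} P. M. Vaidya. Speeding-up linear programming using fast matrix multiplication. \emph{FOCS}, 1989.
\end{thebibliography}

\end{document}
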